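\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\comi}[1]{\langle#1\rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\fc}{\mathfrak c}
\newcommand{\one}{\mathbf 1}

\title{Existence and smoothing effect in critical Lebesgue spaces\\ for the spatially inhomogeneous Landau equation\\ with hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

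\begin{document}
\maketitle

\begin{abstract}
We develop an existence and regularity theory for the spatially inhomogeneous Landau equation with hard potentials in the scale-invariant space $L^3_{x,v}$ with a polynomial velocity weight. In this space the mass density need not be bounded. Every nonnegative datum generates a local weak solution. Near a Maxwellian the solution is global, and it is analytic after a waiting time that tends to zero with the size of the perturbation. Large data in $L^p_{x,v}$, $p>3$, without vacuum are smoothed instantly. A smooth solution can be continued as long as one velocity moment stays in a scale-invariant space $L^q_tL^r_x$ with $r$ finite. The proof combines Serre's compensated integrability with an uncertainty inequality on the spheres along which the Landau operator diffuses.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

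For a nonlinear parabolic equation, one expects existence and smoothing to hold down to the Lebesgue space left invariant by the scaling. The model is Kato's $L^3$ theory of the Navier--Stokes equations \cite{Kato}, together with the Prodi--Serrin criteria. For kinetic equations with velocity diffusion such a theory meets a basic obstacle. The diffusion matrix is a velocity average of the unknown, there is no diffusion in $x$, and the usual hypoelliptic estimates require this average to be bounded in $x$. In this paper we remove that requirement for the Landau equation with hard potentials.

For a density $F(t,x,v)\geq0$ with $x\in\T^3=(\R/2\pi\mathbb Z)^3$ and $v\in\R^3$, the equation is
\begin{equation}\label{Landau}
\cT F:=\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0,
\end{equation}
where, with $\nabla=\nabla_v$,
\[
Q(F,H)=\nabla\cdot(\bar a\nabla H-\bar bH)=\bar a:\nabla^2H+\bar cH .
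\]
The coefficients $\bar a,\bar b,\bar c$ are the convolutions in $v$ of $F$ with
\[
a(z)=|z|^\gamma\big(|z|^2\,\mathrm{Id}-z\otimes z\big),\qquad b(z)=-2|z|^\gamma z,\qquad c(z)=2(3+\gamma)|z|^\gamma .
\]
We assume $0<\gamma\leq1$ throughout. On $\R^3_x\times\R^3_v$ the equation is invariant under
\begin{equation}\label{scaling}
F\longmapsto \lambda F(\lambda t,\lambda x,v),\qquad\lambda>0 .
\end{equation}
This scaling preserves the $L^3_{x,v}$ norm of the datum, with any velocity weight. It also preserves the $L^q_tL^r_x$ norms of velocity moments when $1/q+3/r=1$.

In the spatially homogeneous case, global existence and smoothing for hard potentials are due to Desvillettes--Villani \cite{DV}, and blow-up was excluded for the whole physical range of potentials by Guillen--Silvestre \cite{GS}. Criteria of Prodi--Serrin type for the homogeneous equation were obtained by Alonso--Bagland--Desvillettes--Lods \cite{ABDL}.

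In the inhomogeneous case, global regularity for large data is open in the physical range, while singularities do form for very hard potentials \cite{BCG}. Nothing is known about the regularity of the renormalized solutions of Villani \cite{Vil}. Local solutions for hard potentials were built by Chaturvedi \cite{Cha} in weighted Sobolev spaces, and by Snelson--Taylor \cite{ST} for bounded data with sub-exponential decay; see \cite{HST} for soft potentials. A solution stays smooth while its mass, energy and entropy densities are controlled pointwise in $(t,x)$ \cite{GIMV,HS,Sn}; see also \cite{GHS,SSo}. Snelson--Solomon \cite{SSo} raised the question of Prodi--Serrin criteria in mixed $(t,x,v)$ norms.

Near the Maxwellian $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, global solutions were constructed by Guo \cite{Guo}. The admissible class of data was later enlarged in \cite{CTW,KGH,DLSS}. Duan--Liu--Sakamoto--Strain \cite{DLSS} work in a Wiener algebra in $x$, and they point out the problem of finding the optimal space of data. Cao--Li--Xu \cite{CLX} proved that these solutions are analytic at positive times, extending the result of Morimoto--Xu \cite{MX} for Maxwellian molecules. We refer to \cite{HJL} for Gevrey smoothing with soft potentials and to \cite{Cha2} for the stability of vacuum. For very soft potentials, a critical theory of a different kind is developed by Chen--Nguyen--Yang \cite{CNY}. As far as we know, every existence theorem and every continuation criterion available for hard potentials assumes that some velocity moments are bounded in $x$.

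Two tools replace this bound here. The first is Serre's compensated integrability \cite{Serre}, which he applied to the moment tensor of a kinetic equation. We apply it to the moment tensor of a \emph{convex function} of $F$. It gives a gain of integrability at the points $(t,x)$ where this function is spread out in velocity. The second is an uncertainty inequality, which shows that at the other points the growth terms are absorbed by the dissipation. Neither step uses an upper or a lower bound on $\bar a$. Together they give a nonlinear counterpart of the Strichartz estimates of Castella--Perthame \cite{CP}, which Ars\'enio \cite{Ars} used for the cutoff Boltzmann equation in $L^3$.

Fix $k\geq12$ and set
\[
\norm F_{L^p_k}=\norm{\comi v^kF}_{L^p(\T^3\times\R^3)},\qquad M_l(t,x)=\int_{\R^3}\comi v^lF\,dv .
\]
A \emph{weak solution} on $[0,T]$ is a function $0\leq F\in L^\infty(0,T;L^p_k)$, for some $p\geq3$, such that
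\begin{equation}\label{weak}
\int_0^T\!\!\iint F\big(\cT\varphi+\bar a:\nabla^2\varphi+2\bar b\cdot\nabla\varphi\big)+\iint F_0\,\varphi(0)=0
\end{equation}
for all $\varphi\in C_c^\infty([0,T)\times\T^3\times\R^3)$. A solution is \emph{regular} on an interval if it is positive and $C^\infty$, and each of its derivatives has a Gaussian bound in $v$, uniformly in $x$ and locally uniformly in $t$.

\begin{theorem}[Large data]\label{thm:local}
Let $3\leq p<\infty$ and $0\leq F_0\in L^p_k$.
\begin{enumerate}
\item[(i)] There are $T>0$ and a weak solution $F$ on $[0,T]$ with $\sup_t\norm{F(t)}_{L^p_k}\leq C_p\norm{F_0}_{L^p_k}$ and $F(t)\to F_0$ in $L^p_k$ as $t\to0$. If $p>3$ one can take $T=c_p\min\{1,\norm{F_0}_{L^p_k}^{-p/(p-3)}\}$.
\item[(ii)] If $p>3$ and $F_0$ has a positive lower bound on $\T^3\times B$ for some ball $B$, then $F$ is regular on $(0,T]$.
\end{enumerate}
\end{theorem}

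\begin{theorem}[Global solutions in the critical space]\label{thm:global}\
\begin{enumerate}
\item[(i)] For every $\tau_*>0$ there is $\eps>0$ with the following property. If $F_0\geq0$ has the same total mass, momentum and energy as $\mu$, and
\[
\norm{F_0-\mu}_{L^3_k}\leq\eps,
\]
then \eqref{Landau} has a global weak solution. For every $t\geq\tau_*$ it is real analytic in $(x,v)$ and satisfies $\norm{\mu^{-1/2}(F(t)-\mu)}_{L^\infty_xL^2_v}\leq Ce^{-ct}$.
\item[(ii)] There is $\eps_0>0$ such that every $F_0\geq0$ on $\R^3\times\R^3$ with $\norm{\comi v^kF_0}_{L^3(\R^6)}\leq\eps_0$ generates a global weak solution in the whole space, with
\[
\sup_{t>0}\norm{\comi v^kF(t)}_{L^3(\R^6)}+\norm{M_4}_{L^4((0,\infty)\times\R^3)}\leq C\norm{\comi v^kF_0}_{L^3(\R^6)} .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Prodi--Serrin criteria]\label{thm:PS}
Let $F$ be regular on $(0,T)$, with $T<\infty$. Then $F$ extends beyond $T$ as a regular solution if one of the following holds for some $t_0\in(0,T)$:
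\begin{enumerate}
\item[(a)] $M_4\in L^q(t_0,T;L^r(\T^3))$ with $\frac1q+\frac3r=1$ and $\frac6\gamma\leq r<\infty$;
\item[(b)] $\comi v^kF\in L^4((t_0,T)\times\T^3;L^2_v)$;
\item[(c)] $M_2\in L^2(t_0,T;L^{18/\gamma}(\T^3))$.
\end{enumerate}
If $F$ does not extend, then $\norm{F(t)}_{L^p_k}\geq c_p(T-t)^{-(1-3/p)}$ for $3<p<\infty$ and $T-t\leq1$.
\end{theorem}

\begin{remark}
The norms in Theorem \ref{thm:global} and in (a), (b) are invariant under \eqref{scaling}. For $p<3$ this scaling makes the weighted $L^p(\R^6)$ norm of any datum as small as we please, so a small-data theory below $L^3$ would contain the large-data problem. The data in Theorem \ref{thm:global} may have vacuum regions and density singularities $|x-x_0|^{-\theta}$ with $\theta<1$. Condition (c) involves only the mass and energy densities.
\end{remark}

\begin{remark}
We do not prove uniqueness of the weak solutions. At the endpoint $p=3$ we obtain smoothing only near $\mu$, and only after the waiting time $\tau_*$. The last step of Theorem \ref{thm:global}(i), from small smooth data to analytic solutions, is quoted from \cite{Guo,DLSS,CLX}.
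\end{remark}

\noindent{\bf Notations.} We write $\comi v=(1+|v|^2)^{1/2}$. Inside convolutions, $u$ is the integration variable and $z=v-u$. The sign $\iint$ denotes integration over $\T^3\times\R^3$, and $B_\varrho$ is the ball of radius $\varrho$ centered at $0$. We write $X\lesssim Y$ for $X\leq CY$. Constants may depend on $\gamma$, $k$ and the fixed Lebesgue exponents without mention. The cross product is denoted by $\wedge$, and $L^{\ell,\infty}$ is the weak Lebesgue space.

\section{Critical estimates for regular solutions}

In this section we prove the a priori estimate behind all three theorems, and we deduce Theorem \ref{thm:PS}. Weak solutions are treated in the last section.

Let $F$ be a regular solution and $G=\comi v^kF$. We have $\comi v^kQ(F,\comi v^{-k}g)=\cL g+\fc g$, where
\[
\cL g=\bar a:\nabla^2g-2k\comi v^{-2}\bar av\cdot\nabla g,\qquad \fc=\bar c+\comi v^k\bar a:\nabla^2\comi v^{-k}.
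\]
In particular $\cT G=\cL G+\fc G$. Put $\Lambda=4k+1$ and
\[
\nu(v)=\int F(u)|z|^\gamma du,\qquad \Sigma(v)=\comi v^{-2}\int_{|z|\leq\Lambda\comi u}F(u)\comi u^2|z|^\gamma du .
\]
All growth terms will be bounded by $\Sigma$. To measure its size we define, for $0<s\leq3/2$ and $4\leq r<\infty$,
\begin{equation}\label{W}
W_s(t,x)=\sup_v\int_{|z|\leq\Lambda\comi u}F(u)\comi u^{2+2s}|z|^{\gamma-s}du,\qquad
w_r(I)=\norm{W_{6/r}}_{L^q(I;L^r(\T^3))},
\end{equation}
where $I$ is a time interval and $1/q+3/r=1$.

For $H(t,x,v)\geq0$ we introduce the $4\times4$ moment tensor and its determinant,
\[
A[H]=\int(1,v)\otimes(1,v)\,\comi v^{-2}H\,dv,\qquad S[H]=(\det A[H])^{1/4}.
\]
The quantity $S[H]$ is nondecreasing and homogeneous of degree one in $H$. Our energy functional is
\[
\cU(H;I)=\sup_{t\in I}\iint H+\int_I\iint\Big(\bar a\nabla\sqrt H\cdot\nabla\sqrt H+\nu H\Big)+\norm{S[H]}_{L^{4/3}(I\times\T^3)} .
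\]
To handle large data in $L^3$ we also need the following functions. Let $\Phi_1(0)=\Phi_1'(0)=0$ and $\Phi_1''(\ell)=\min\{\ell,\ell^2\}$. For $L>0$ set $\Phi_L(\ell)=L^3\Phi_1(\ell/L)$. Then, uniformly in $L$,
\begin{equation}\label{Phi}
\ell^2\Phi_L''(\ell)\approx\ell\,\Phi_L'(\ell)\approx\Phi_L(\ell)\approx\min\{\ell^3,\ell^4/L\}.
\end{equation}

\begin{theorem}\label{thm:key}
Let $F$ be regular on $I=[t_1,t_2]$, with $|I|\leq1$. Suppose $w_r(I)\leq K$ for some $r\in[4,\infty)$, and let $3\leq p<\infty$.
\begin{enumerate}
\item[(i)] If $\Phi(\ell)=\ell^p$ or $\Phi=\Phi_L$, then, with a constant independent of $L$,
\[
\cU(\Phi(G);I)\leq C(K)\iint\Phi(G(t_1)).
\]
\item[(ii)] Suppose also that $\norm{F(t_1)}_{L^p_k}+\norm{F(t_1)}_{L^\infty_k}\leq K$, and that $F(t_1)\geq1/K$ on $\T^3\times B$ for a ball $B$. Then for every $\delta>0$ and every derivative $\partial$ in $(t,x,v)$ there are $C,\alpha>0$, depending only on $K,B,\delta,\partial$, such that
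\begin{equation}\label{gauss}
F\geq C^{-1}e^{-C|v|^2}\quad\text{and}\quad|\partial F|\leq Ce^{-\alpha|v|^2}\qquad\text{for }t\in[t_1+\delta,t_2].
\end{equation}
\end{enumerate}
\end{theorem}

The proof rests on two propositions, which are proved in Sections \ref{sec:energy} and \ref{sec:point}.

\begin{proposition}[Trilinear and energy estimates]\label{prop:energy}
Let $F$ be regular on $I=[t_1,t_2]$, with $|I|\leq1$. Let $H\geq0$ be a $C^2$ function with $\sqrt H\in C^1$, both decaying rapidly in $v$ together with these derivatives.
\begin{enumerate}
\item[(i)] We have $\fc\leq C\Sigma$ and $\Sigma\lesssim\comi v^{-3}M_4$. If $s\leq\gamma$ then $W_s\lesssim M_4$. For all $0<s\leq 3/2$, $p\geq3$ and $L>0$,
\begin{equation}\label{Wbound}
W_s+M_4\lesssim\min\Big\{\norm G_{L^2_v},\ S[G^p]^{1/p},\ L+S[\Phi_L(G)]^{1/3}\Big\}.
\end{equation}
\item[(ii)] For $4\leq r<\infty$,
\begin{equation}\label{tri}
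\int_I\iint\Sigma H\lesssim\big(w_r(I)^{2/5}+w_r(I)\big)\,\cU(H;I).
\end{equation}
\item[(iii)] Suppose that, for some $c_0>0$ and some integrable $R\geq0$,
\begin{equation}\label{sub}
\cT H\leq\cL H-c_0\,\bar a\nabla\sqrt H\cdot\nabla\sqrt H+R .
\end{equation}
Then
\begin{align}
\iint H(t_2)&\leq\iint H(t_1)+\int_I\iint(C\Sigma H+R),\label{en0}\\
\cU(H;I)&\leq C(c_0)\Big(\iint H(t_1)+\int_I\iint(\Sigma H+R)\Big).\label{en}
\end{align}
\end{enumerate}
\end{proposition}

\begin{proposition}[Propagation of pointwise bounds]\label{prop:point}
Let $I=[t_1,t_2]$, with $|I|\leq1$.
\begin{enumerate}
\item[(i)] Let $F$ be regular on $I$ and $p_0\geq6$. If $\cU(G^{p_0};I)^{1/p_0}+\norm{F(t_1)}_{L^\infty_k}\leq K$, then $\sup_I\norm F_{L^\infty_k}\leq C(K)$.
\item[(ii)] Let $F$ be a solution which is continuous on $I$ and smooth for $t>t_1$. If $0\leq F\leq K\comi v^{-k}$ and $F(t_1)\geq1/K$ on $\T^3\times B$, then $F\geq c(K,B)>0$ on $I\times\T^3\times B'$. Here $B'$ is the concentric ball of half the radius.
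\end{enumerate}
\end{proposition}

We also use two known results on bounded solutions. The first follows from Snelson \cite[Theorems 1.1, 1.3 and Corollary 1.2]{Sn}, since its hypotheses control the mass, energy and entropy densities. The second is due to Snelson--Taylor \cite[Theorems 1.1, 1.2 and Section 6]{ST}.

\begin{lemma}[\cite{Sn,ST}]\label{lem:known}\
\begin{enumerate}
\item[(i)] If $F$ is a smooth solution on $[t_1,t_2]$ with $0\leq F\leq K\comi v^{-k}$ and $M_0\geq1/K$, then \eqref{gauss} holds, with constants depending only on $K,\delta,\partial$.
\item[(ii)] Let $F_0\geq0$ satisfy $\norm{e^{\comi v}F_0}_{W^{1,\infty}}\leq K$, and $F_0\geq1/K$ on $\T^3\times B_1$. Then there are $T=T(K)>0$ and a solution $0\leq F\leq Ce^{-\comi v/2}$ of \eqref{Landau} which is continuous on $[0,T]$ and smooth for $t>0$. It is unique among nonnegative classical solutions with bounded $M_3$.
\end{enumerate}
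\end{lemma}

By part (i) and Proposition \ref{prop:point}(ii), the solution in part (ii) is regular on $(0,T]$.

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $H=\Phi(G)$. Then
\[
\cT H=\cL H-\Phi''(G)\,\bar a\nabla G\cdot\nabla G+\fc\,G\Phi'(G).
\]
Since $\Phi\Phi''\gtrsim(\Phi')^2$ and $\ell\Phi'\lesssim\Phi$, inequality \eqref{sub} holds with $R=C\Sigma H$. By \eqref{en} and \eqref{tri}, on every subinterval $J=[t',t'']$,
\[
\cU(H;J)\leq C\iint H(t')+C\big(w_r(J)^{2/5}+w_r(J)\big)\cU(H;J).
\]
The last term is absorbed when $w_r(J)$ is small. As $w_r^q$ is additive, $I$ is the union of at most $C(K)$ such intervals. This proves (i).

For (ii), apply (i) with the exponent $p_0=\max\{p,6\}$. Then apply both parts of Proposition \ref{prop:point}, and finally Lemma \ref{lem:known}(i).
\end{proof}

\begin{corollary}\label{cor:close}\
\begin{enumerate}
\item[(i)] If $F$ is regular on $[t_1,T)$, $T<\infty$, and $w_r([t_1,T))<\infty$ for some $r\in[4,\infty)$, then $F$ extends beyond $T$ as a regular solution.
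\item[(ii)] Let $F$ be regular on $I=[t_1,t_2]$, $|I|\leq1$, and let $p\geq3$. If $\eta=|I|^{1-3/p}\norm{F(t_1)}_{L^p_k}$ is smaller than a constant $c_p$, then $w_{4p/3}(I)\leq C\eta\leq1$.
\item[(iii)] For the same $F$ and $I$, if $\eta=L|I|^{1/4}+\big(\iint\Phi_L(G(t_1))\big)^{1/3}$ is smaller than a constant $c$ for some $L>0$, then $w_4(I)\leq C\eta\leq1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) We may assume $T-t_1\leq1$. By Theorem \ref{thm:key}(ii), the functions $F(t)$ with $t$ near $T$ satisfy the hypotheses of Lemma \ref{lem:known}(ii) with a fixed $K$. We restart the equation from such a time and use uniqueness.

(ii) Let $J=[t_1,t]$ and $r=4p/3$, so that $1/q=1-9/(4p)$. By \eqref{Wbound} and H\"older's inequality in time,
\[
w_r(J)\leq|J|^{1-3/p}\norm{W_{6/r}}_{L^r(J\times\T^3)}\lesssim|J|^{1-3/p}\,\cU(G^p;J)^{1/p}.
\]
As long as $w_r(J)\leq1$, Theorem \ref{thm:key}(i) bounds the right side by $C\eta$. If $C\eta\leq1/2$, the claim follows by continuity in $t$.

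(iii) The argument is the same, starting from $w_4(J)\lesssim L|J|^{1/4}+\cU(\Phi_L(G);J)^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PS}]
By Proposition \ref{prop:energy}(i), condition (a) makes $w_r([t_0,T))$ finite, and (b) makes $w_4([t_0,T))$ finite. Corollary \ref{cor:close}(i) then applies. The blow-up rate follows from parts (i) and (ii) of the same corollary.

It remains to reduce (c) to (a). Let $r=18/\gamma$, $\theta=1/(r-1)$ and $l=2+(2-\gamma)(r-1)\geq r+1$. We compute
\[
a(z):\nabla^2\comi v^l+2b(z)\cdot\nabla\comi v^l=l|z|^\gamma\comi v^{l-2}\Big(2|u|^2-2|v|^2+(l-2)\frac{|u\wedge v|^2}{\comi v^2}\Big)\leq l^2|z|^\gamma\comi v^{l-2}|u|^2 .
\]
Since $M_l$ is log-convex in $l$, it follows that
\begin{align*}
\frac d{dt}\norm{M_l}_{L^1_x}&\leq C\int\big(M_2M_{l-2+\gamma}+M_{2+\gamma}M_{l-2}\big)dx\\
&\leq C\int M_2^{1+\theta}M_l^{1-\theta}dx\leq C\norm{M_2}_{L^r_x}^{1+\theta}\norm{M_l}_{L^1_x}^{1-\theta}.
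\end{align*}
Under (c), $\norm{M_l}_{L^1_x}$ is therefore bounded on $[t_0,T)$. Next, $M_4\leq M_2^{1-2\theta}M_{r+1}^{2\theta}$ gives
\[
\norm{M_4}_{L^{6/\gamma}_x}\leq\norm{M_2}_{L^r_x}^{1-2\theta}\norm{M_{r+1}}_{L^1_x}^{2\theta}\in L^2(t_0,T).
\]
This implies (a) with the space exponent $6/\gamma$, for which $q=2/(2-\gamma)\leq2$.
\end{proof}

\section{Trilinear and energy estimates}\label{sec:energy}

This section contains the proof of Proposition \ref{prop:energy}. In the three lemmas below, $(t,x)$ is fixed.

\subsection{Analysis of the weighted collision operator}

Let $\cL^*$ be the formal adjoint of $\cL$ in $L^2_v$, and let $\chi(v)=\comi v^{-2}(1,v)\in\R^4$.

\begin{lemma}\label{lem:coef}
We have
\[
\fc\leq C\Sigma,\qquad\cL^*1\leq-\nu+C\Sigma,\qquad|\cL^*\chi|\lesssim\nu+\Sigma,\qquad\Sigma\lesssim\comi v^{-3}M_4 .
\]
\end{lemma}

\begin{proof}
We use the identities
\[
\operatorname{tr}a=2|z|^{2+\gamma},\qquad av\cdot v=|z|^\gamma|u\wedge v|^2,\qquad b\cdot v+\operatorname{tr}a=-2|z|^\gamma z\cdot u .
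\]
They give
\begin{align*}
\fc&=\int F(u)|z|^\gamma\Big[2(3+\gamma)-2k\frac{|z|^2}{\comi v^2}+k(k+2)\frac{|u\wedge v|^2}{\comi v^4}\Big]du,\\
\cL^*1&=\int F(u)|z|^\gamma\Big[-2(3+\gamma)-4k\frac{z\cdot u}{\comi v^2}-4k\frac{|u\wedge v|^2}{\comi v^4}\Big]du .
\end{align*}
Let $y=\comi u/\comi v$. Then $|1-y|\leq|z|/\comi v\leq1+y$ and $|u\wedge v|\leq y\comi v^2$. If $|z|>\Lambda\comi u$, then $y\leq1/(4k)$ and both brackets are at most $-1$. If $|z|\leq\Lambda\comi u$, then $y\geq1/(\Lambda+1)$ and both brackets are at most $-1+Cy^2$. This proves the first two inequalities. The same dichotomy gives
\[
\comi v^{-2}|\bar a|+\comi v^{-1}|\bar b|+|\cL^*1|\lesssim\int F(u)|z|^\gamma(1+y^2)\,du\lesssim\nu+\Sigma .
\]
The third inequality follows, because $|\nabla^j\chi|\lesssim\comi v^{-j}$ and
\[
\cL^*\chi=\bar a:\nabla^2\chi+2\big(\bar b+k\comi v^{-2}\bar av\big)\cdot\nabla\chi+\chi\,\cL^*1 .
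\]
For the last one, note that $|z|^\gamma\lesssim\comi u\lesssim\comi u^2/\comi v$ when $|z|\leq\Lambda\comi u$.
\end{proof}

\subsection{The moment tensor and an uncertainty inequality}

For a function $H(v)\geq0$ we write $h=\comi v^{-2}H$, $n=\int h\,dv$ and $S=S[H]$.

\begin{lemma}\label{lem:cov}
There are a point $\bar v$ and a unit vector $e$ such that
\begin{equation}\label{thin}
\int|e\cdot(v-\bar v)|^sh\,dv\leq n^{1-2s/3}S^{2s/3}\qquad(0<s\leq3/2).
\end{equation}
Moreover,
\begin{equation}\label{level}
|\{h>\ell\}|\lesssim(S/\ell)^{2/3}\qquad(\ell>0).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $n>0$. Let $\bar v$ and $\Theta$ be the mean and the covariance matrix of $h/n$. Then $\det A[H]=n^4\det\Theta$. Let $e$ be an eigenvector for the least eigenvalue of $\Theta$. By Jensen's inequality, the integral in \eqref{thin} is at most $n(\det\Theta)^{s/6}$, which is the right side of \eqref{thin}.

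Let $E=\{h>\ell\}$, and let $\Theta_E$ be the covariance matrix of the uniform distribution on $E$. By Chebyshev's inequality, half of $E$ lies in an ellipsoid of volume $C(\det\Theta_E)^{1/2}$. Since $h\geq\ell\one_E$, we get $S^4\geq\ell^4|E|^4\det\Theta_E\gtrsim\ell^4|E|^6$.
\end{proof}

The next inequality is the main point of the argument. A single particle of velocity $u$ produces diffusion only along the spheres centered at $u$. But a sphere meets a thin slab in a small band, so this degenerate diffusion still penalizes concentration near a plane.

\begin{lemma}[Uncertainty inequality]\label{lem:unc}
There is $\eta_0>0$ such that, for $0<\eta\leq\eta_0$ and $0<s\leq3/2$,
\begin{equation}\label{unc}
\int\Sigma H\,dv\lesssim\eta\int\bar a\nabla\sqrt H\cdot\nabla\sqrt H\,dv+\eta^{-s}\,W_s\,n^{1-2s/3}S^{2s/3}.
\end{equation}
\end{lemma}

\begin{proof}
A band $E=\{\sigma\in\mathbb S^2:|e\cdot\sigma-\ell|\leq\eps\}$ has area at most $4\pi\eps$. By the inequalities of H\"older and Ladyzhenskaya on $\mathbb S^2$,
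\[
\int_Ef^2\lesssim\eps^{1/2}\norm f_{L^4}^2\lesssim\eps^{1/2}\norm f_{L^2}\big(\norm{\nabla_\sigma f}_{L^2}+\norm f_{L^2}\big).
\]
For $\eps$ below an absolute constant, this yields
\begin{equation}\label{band}
\int_{\mathbb S^2}f^2\leq C\eps\int_{\mathbb S^2}|\nabla_\sigma f|^2+2\int_{\mathbb S^2\setminus E}f^2 .
\end{equation}

Fix $u$, and let $\bar v,e$ be as in Lemma \ref{lem:cov}. On each sphere $v=u+|z|\sigma$ we apply \eqref{band} to $f=\sqrt h$, with the band $\{|e\cdot(v-\bar v)|\leq\eps|z|\}$. On this sphere $a(z)\nabla f\cdot\nabla f=|z|^\gamma|\nabla_\sigma f|^2$. Integrating over the radii, with $\Omega=\{v:|z|\leq\Lambda\comi u\}$, we obtain
\[
\int_\Omega|z|^\gamma h\,dv\leq C\eps\int_\Omega a(z)\nabla\sqrt h\cdot\nabla\sqrt h\,dv+2\eps^{-s}\int_\Omega|z|^{\gamma-s}|e\cdot(v-\bar v)|^sh\,dv .
\]
Since $\sqrt h=\comi v^{-1}\sqrt H$ and $av\cdot v=|z|^\gamma|u\wedge v|^2$, we have
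\[
a\nabla\sqrt h\cdot\nabla\sqrt h\leq2a\nabla\sqrt H\cdot\nabla\sqrt H+2\comi u^2|z|^\gamma h .
\]
Choose $\eps=\eta\comi u^{-2}$. For small $\eta$, the contribution of the last term is absorbed by the left side. Now multiply by $F(u)\comi u^2$ and integrate in $u$. The result is
\[
\int\Sigma H\,dv\lesssim\eta\int\bar a\nabla\sqrt H\cdot\nabla\sqrt H\,dv+\eta^{-s}W_s\int|e\cdot(v-\bar v)|^sh\,dv ,
\]
and \eqref{thin} gives \eqref{unc}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:energy}}

{\bf (i) Bounds on the coefficients.} The first two bounds are in Lemma \ref{lem:coef}. If $s\leq\gamma$, the kernel in \eqref{W} is at most $C\comi u^{2+s+\gamma}\leq C\comi u^4$, so $W_s\lesssim M_4$.

For general $s$, this kernel is at most $C\comi u^5|z|^{\gamma-3/2}$. Because $\gamma>0$, the functions $\comi u^{6-k}|z|^{\gamma-3/2}$ and $\comi u^{5-k}$ are bounded in $L^1_u\cap L^{\ell_0}_u$ for some $\ell_0>2$, uniformly in $v$. For $2\leq\ell\leq\infty$ we have $L^{\ell,\infty}\subset L^{\ell_0'}+L^\infty$. Hence
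\begin{equation}\label{Wweak}
W_s+M_4\lesssim\norm{\comi v^{-1}G}_{L^{\ell,\infty}_v}.
\end{equation}
This gives the first bound in \eqref{Wbound}. Since $(\comi v^{-1}G)^p\leq\comi v^{-2}G^p$, inequality \eqref{level} shows that
\[
\norm{\comi v^{-1}G}_{L^{2p/3,\infty}_v}\lesssim S[G^p]^{1/p},
\]
which gives the second. For the third, split $G\leq L+G\one_{G>L}$. Apply \eqref{Wweak} to the two parts, with $\ell=\infty$ and $\ell=2$, and use $G^3\one_{G>L}\lesssim\Phi_L(G)$.

\medskip\noindent{\bf (ii) Trilinear estimate.} Take $s=6/r$ in \eqref{unc}. H\"older's inequality, first in $x$ and then in $t$, gives
\[
\int_I\int W_s\,n^{1-4/r}S^{4/r}dxdt\leq w_r(I)\,\Big(\sup_I\norm n_{L^1_x}\Big)^{1-4/r}\norm S_{L^{4/3}(I\times\T^3)}^{4/r}\leq w_r(I)\,\cU(H;I).
\]
Thus the left side of \eqref{tri} is at most $C(\eta+\eta^{-3/2}w_r(I))\cU(H;I)$. Choose $\eta=\eta_0\min\{1,w_r(I)^{2/5}\}$.

\medskip\noindent{\bf (iii) Energy estimate.} Let $\mathcal N=\cL H+R-\cT H$, so that $\mathcal N\geq c_0\bar a\nabla\sqrt H\cdot\nabla\sqrt H\geq0$. Integrating and using Lemma \ref{lem:coef}, we get for $t\in I$
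\begin{equation}\label{basic}
\iint H(t)+\int_{t_1}^t\iint(\mathcal N+\nu H)\leq\iint H(t_1)+\int_{t_1}^t\iint(C\Sigma H+R).
\end{equation}
This proves \eqref{en0} and bounds the first two parts of $\cU$.

For the third part we use Serre's theorem \cite[Theorem 2.3]{Serre}. If $\mathcal O\subset\R^4$ is a bounded convex open set, and $A$ is a $C^1$ field of symmetric positive semi-definite $4\times4$ matrices on $\overline{\mathcal O}$, then
\begin{equation}\label{serre}
\norm{(\det A)^{1/4}}_{L^{4/3}(\mathcal O)}\leq C\big(\norm{A\vec n}_{L^1(\partial\mathcal O)}+\norm{\operatorname{Div}A}_{L^1(\mathcal O)}\big).
\end{equation}
Here $\vec n$ is the unit normal and $\operatorname{Div}$ is the row-wise divergence. We apply this to $\zeta(x)A[H]$ on the product of $(t_1,t_2)$ with a large ball, where $\zeta\geq0$ is a cutoff equal to $1$ on a period cell. We have $|A[H]|\lesssim\int H\,dv$ and
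\[
\operatorname{Div}_{t,x}A[H]=\int\chi\,\cT H\,dv=\int\big(H\,\cL^*\chi+(R-\mathcal N)\chi\big)dv .
\]
By Lemma \ref{lem:coef},
\[
\norm{S[H]}_{L^{4/3}(I\times\T^3)}\lesssim\sup_I\iint H+\int_I\iint\big(\nu H+\Sigma H+R+\mathcal N\big).
\]
Together with \eqref{basic}, this proves \eqref{en}.\qed

\section{Pointwise estimates}\label{sec:point}

Here we prove Proposition \ref{prop:point} and a lemma of De Giorgi type. The iterations are the classical ones of Moser and De Giorgi; see \cite{GIMV} for kinetic equations with bounded, uniformly elliptic coefficients. In our setting the gain of integrability comes from $S[H]$.

\subsection{Two interpolation inequalities}

We keep the notation $h$ and $S$, and we write $\cI=\int|\nabla\sqrt H|^2dv$. Let $\underline a=\underline a(t,x)$ be the infimum over $v$ of the least eigenvalue of $\bar a$.

\begin{lemma}\label{lem:interp}
For $1\leq\kappa\leq2$ and $\ell\geq6$,
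\begin{align}
\int h^\kappa dv&\lesssim\cI^{(9\kappa-6)/7}S^{(6-2\kappa)/7},\label{gain}\\
M_4&\lesssim\underline a^{4/9}\norm G_{L^\ell_v}^{5/9}.\label{ellip}
\end{align}
The second inequality holds for any function $F(v)\geq0$.
\end{lemma}

\begin{proof}
Sobolev's inequality gives $\norm h_{L^3_v}\lesssim\cI$. With \eqref{level}, we obtain
\[
|\{h>\rho\}|\lesssim\min\{(S/\rho)^{2/3},(\cI/\rho)^3\}.
\]
Multiply by $\rho^{\kappa-1}$ and integrate, splitting at $\rho=\cI^{9/7}S^{-2/7}$. This proves \eqref{gain}.

Fix $v$ and a unit vector $\xi$. Set $\omega(u)=|z|^\gamma|z\wedge\xi|^2$, so that $\int F\omega\,du=\bar a\xi\cdot\xi$. By H\"older's inequality,
\[
M_4\leq(\bar a\xi\cdot\xi)^{4/9}\Big(\int G(u)\comi u^{36/5-k}\omega^{-4/5}du\Big)^{5/9}.
\]
We have $\omega\geq\min\{1,|z|\}|z\wedge\xi|^2$. Hence $\omega^{-24/25}$ is integrable on unit balls, uniformly in the ball and in $v,\xi$. Since $k-36/5>3$, the function $\comi u^{36/5-k}\omega^{-4/5}$ is uniformly bounded in $L^1\cap L^{6/5}$. This proves \eqref{ellip}.
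\end{proof}

\subsection{Proof of Proposition \ref{prop:point}}

{\bf (i) Upper bound.} Let $\kappa=82/81$. The exponents in \eqref{gain} are then $4/9$ and $46/81$, and their sum is $\kappa$. Since $\Sigma H^\kappa\lesssim M_4h^\kappa$, Lemma \ref{lem:interp} gives
\[
\int\Sigma H^\kappa dv\lesssim\norm G_{L^{p_0}_v}^{5/9}\,(\underline a\,\cI)^{4/9}S^{46/81}.
\]
Here $\underline a\,\cI\leq\int\bar a\nabla\sqrt H\cdot\nabla\sqrt H\,dv$, and $\norm G_{L^{p_0}_v}$ is bounded in $L^6(I\times\T^3)$ by $CK$. Because
\[
\frac59\cdot\frac16+\frac49+\frac{46}{81}\cdot\frac34=\frac{52}{54}\leq1,
\]
H\"older's inequality in $(t,x)$ yields
\begin{equation}\label{moser}
\int_I\iint\Sigma H^\kappa\leq C(K)\,\cU(H;I)^\kappa .
\end{equation}
No lower bound on $\underline a$ has been used.

Let $p_j=p_0\kappa^j$. The function $G^{p_j}$ satisfies \eqref{sub} with $c_0=2$ and $R=Cp_j\Sigma G^{p_j}$, where $C$ does not depend on $j$. Also $\norm{G(t_1)}_{L^{p_j}}\leq K$ by interpolation. By \eqref{en} and \eqref{moser},
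\[
\cU(G^{p_{j+1}};I)\leq CK^{p_{j+1}}+C(K)\,p_{j+1}\,\cU(G^{p_j};I)^\kappa .
\]
Thus $Y_j=\max\{K,\cU(G^{p_j};I)^{1/p_j}\}$ satisfies $Y_{j+1}\leq(C(K)p_{j+1})^{1/p_{j+1}}Y_j$. The infinite product converges, and $\sup_I\norm G_{L^\infty}\leq\limsup Y_j\leq C(K)$.

\medskip\noindent{\bf (ii) Lower bound.} Let $B$ have center $v_0$ and radius $\varrho$, and put $\psi=\varrho^2-|v-v_0|^2$. On $B$,
\[
a(z):\nabla^2\psi^3=12\,|z|^\gamma\psi\,\big(2|z\wedge(v-v_0)|^2-\psi|z|^2\big).
\]
For $v\in B$ we have $F(u)\leq C(K,B)\comi z^{-k}$. If $|v-v_0|\geq\varrho/2$, the expression above is negative only when $z$ lies in a cone of solid angle $O(\psi/\varrho^2)$. If $|v-v_0|\leq\varrho/2$, then $\psi\geq3\varrho^2/4$. In both cases
\[
\bar a:\nabla^2\psi^3\geq-C_1\psi^3,\qquad C_1=C_1(K,B).
\]
So $K^{-1}\varrho^{-6}e^{-C_1(t-t_1)}\psi^3$ is a subsolution of $\cT-\bar a:\nabla^2$ on $\T^3\times B$, and it vanishes on the boundary. Since $\bar c\geq0$, $F$ is a supersolution. The maximum principle concludes the proof.\qed

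\subsection{A De Giorgi lemma}

The next lemma gives a pointwise bound at one time $t_*$. It needs subcritical control of $W_{3/2}$ only on intervals ending at $t_*$, and ellipticity only at most times.

\begin{lemma}\label{lem:DG}
There is $N=N(\gamma)$, and for all $K\geq1$ and $0<\beta\leq1$ there is $\delta>0$, such that the following holds. Let $F$ be regular on $I=[t_*-\tau,t_*]$, with $\tau\leq1$. Let $g$ be smooth, tend to $0$ as $|v|\to\infty$ uniformly in $(t,x)$, and satisfy
\begin{equation}\label{gsub}
\cT g\leq\cL g+K\Sigma(1+g)\qquad\text{on }\{g>0\}.
\end{equation}
Assume that there is a measurable set $\cG\subset I$ such that
\begin{equation}\label{morrey}
w_4([t_*-\sigma,t_*])\leq K\sigma^\beta\quad\text{and}\quad\big|[t_*-\sigma,t_*]\setminus\cG\big|\leq\sigma/4\qquad(0<\sigma\leq\tau),
\end{equation}
and such that at every $(t,x)\in\cG\times\T^3$ one of the following holds:
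\begin{enumerate}
\item[(A)] $|\{v\in B_1:F\geq1/K\}|\geq1/K$;
\item[(B)] $|\{v\in B_1:g\geq2\}|\geq1/K$ and $\int g_+^3dv\leq K$.
\end{enumerate}
If $\cU\big((g-\frac12)_+^3;I\big)\leq\delta\tau^N$, then $g(t_*)\leq1$.
\end{lemma}

\begin{proof}
In this proof constants depend on $K$. Set
\[
\ell_j=1-\frac1{j+2},\qquad H_j=(g-\ell_j)_+^3,\qquad t_j=t_*-2^{-j}\tau,\qquad U_j=\cU(H_j;[t_j,t_*]).
\]
The sequence $U_j$ is nonincreasing, and we may assume $U_0\leq1$. On $\{g>\ell_{j+1}\}$ we have $g-\ell_j\geq(j+3)^{-2}$. Hence $H_{j+1}$ satisfies \eqref{sub} with $c_0=8/3$ and $R=C(j+3)^2\Sigma H_j$.

We apply \eqref{en} from an initial time in $\cG_j=\cG\cap[t_j,t_{j+1}]$ and average over $\cG_j$. This set has measure at least $2^{-j-2}\tau$. With \eqref{tri} and \eqref{morrey}, and with $\theta=2\beta/5$, we get
\begin{equation}\label{rec0}
U_{j+1}\lesssim2^j\tau^{-1}\int_{\cG_j}\iint H_{j+1}+(j+3)^22^{-\theta j}U_j .
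\end{equation}

We claim that, for some $\kappa_0=\kappa_0(\gamma)\in(1,17/15)$,
\begin{equation}\label{super}
\int_{\cG_j}\iint H_{j+1}\lesssim(j+3)^2U_j^{\kappa_0}.
\end{equation}
At points where (B) holds, \eqref{level} gives $S[H_j]\gtrsim1$. There $\int H_{j+1}dv\leq K\lesssim S[H_j]^{4/3}$, so these points contribute at most $CU_j^{4/3}$.

Let $E\subset\cG_j\times\T^3$ be the set where (A) holds. On $E$ we have $\nu\gtrsim\comi v^\gamma$. We also have $\underline a\gtrsim1$, by \eqref{ellip} applied to $K^{-1}\one_{B_1\cap\{F\geq1/K\}}$. Take $\kappa=17/15$ in \eqref{gain}; the exponents are then $3/5$ and $8/15$. With $h_j=\comi v^{-2}H_j$, H\"older's inequality gives
\[
\int_E\int h_j^\kappa\,dv\lesssim U_j^\kappa,\qquad\int_E\int\comi v^\gamma H_j\,dv\lesssim U_j .
\]
Let $\vartheta=\gamma/(\gamma+2\kappa)$ and $\kappa_0=1-\vartheta+\kappa\vartheta$. Then $H_j^{\kappa_0}=(\comi v^\gamma H_j)^{1-\vartheta}(h_j^\kappa)^\vartheta$, so $\int_E\int H_j^{\kappa_0}dv\lesssim U_j^{\kappa_0}$. Finally $H_{j+1}\leq(j+3)^{6(\kappa_0-1)}H_j^{\kappa_0}$ and $6(\kappa_0-1)<2$. This proves \eqref{super}.

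By \eqref{rec0} and \eqref{super},
\[
U_{j+1}\leq C_1(j+3)^2\big(2^{-\theta j}+2^j\tau^{-1}U_j^{\kappa_0-1}\big)U_j .
\]
The sequence $\Pi_j=\prod_{i<j}2C_1(i+3)^22^{-\theta i}$ tends to zero faster than any geometric sequence. Take $N=1/(\kappa_0-1)$, and $\delta\leq1$ so small that $2^j(\delta\Pi_j)^{\kappa_0-1}\leq2^{-\theta j}$ for all $j$. By induction, $U_j\leq\delta\tau^N\Pi_j$. Therefore $\iint(g(t_*)-1)_+^3\leq\lim U_j=0$.
\end{proof}

We apply the lemma to two functions.

\medskip\noindent\emph{Lower bounds.} Let $m>0$ and $0<\varrho\leq1$. Choose $\varphi\in C_c^\infty(B_\varrho)$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $B_{\varrho/2}$, and set
\begin{equation}\label{gminus}
g_-=4\comi v^k(\varphi-F/m).
\end{equation}
Then $\cT g_-=\cL g_-+\fc g_--4\comi v^kQ(F,\varphi)$. For $|v|\leq1$ we have $|z|\leq2\comi u$, hence $-Q(F,\varphi)\leq C|\bar a|\leq C\Sigma$. So \eqref{gsub} holds with $K=K(m,\varrho)$.

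At every $(t,x)$, either $F\geq m/2$ on half of $B_{\varrho/2}$, or $g_-\geq2$ on half of $B_{\varrho/2}$. Thus (A) or (B) always holds, and we can take $\cG=I$. The conclusion $g_-(t_*)\leq1$ implies that $F(t_*)\geq3m/4$ on $\T^3\times B_{\varrho/2}$.

\medskip\noindent\emph{Upper bounds.} The function $G/L$ satisfies \eqref{gsub} for every $L>0$. Comparing the integrands in $\cU$, we see that for $p\geq3$
\begin{equation}\label{gplus}
\cU\big((G/L-\tfrac12)_+^3;I\big)\lesssim L^{-p}\,\cU(G^p;I).
\end{equation}
So the smallness hypothesis is met by taking $L$ large.

\section{Existence and regularization effect of weak solutions}

We now prove Theorems \ref{thm:local} and \ref{thm:global}. Given $0\leq F_0\in L^p_k$, let $F_0^n$ be the sum of $\mu/n$ and a mollified, compactly supported truncation of $F_0$, chosen so that $F_0^n\to F_0$ in $L^p_k$. Let $F^n$ be the solution from Lemma \ref{lem:known}(ii), continued to a maximal interval on which it is regular for $t>0$. The estimates of Section 2 apply to $F^n$ on intervals starting at $t=0$, by letting $t_1\downarrow0$ and using dominated convergence.

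\begin{proof}[Proof of Theorem \ref{thm:local}(i)]
We may assume $F_0\neq0$. If $p>3$, take $T$ as in the statement. If $p=3$, then \eqref{Phi} and the convergence of $F_0^n$ in $L^3_k$ give
\[
\sup_n\iint\Phi_L(\comi v^kF_0^n)\to0\qquad\text{as }L\to\infty .
\]
In this case we choose first $L$ and then $T\leq1$ so that Corollary \ref{cor:close}(iii) applies. In both cases Corollary \ref{cor:close} shows, for large $n$, that $F^n$ is regular on $(0,T]$. With Theorem \ref{thm:key}(i), it also gives
\begin{equation}\label{unif}
w_{4p/3}([0,T])\leq1,\qquad\cU\big((G^n)^p;[0,T]\big)\lesssim\norm{F_0^n}_{L^p_k}^p .
\end{equation}
Moreover $w_{4p/3}([0,t])\to0$ as $t\to0$, uniformly in $n$.

The sequence $F^n$ is bounded in $L^\infty(0,T;L^3_{k-1})$, and
\[
\cT F^n=\nabla^2:(\bar a^nF^n)-2\nabla\cdot(\bar b^nF^n),
\]
where $\bar a^nF^n$ and $\bar b^nF^n$ are bounded in $L^\infty_tL^{3/2}_{\rm loc}$. Along a subsequence, $F^n(t)\rightharpoonup F(t)$ in $L^p_k$ for every $t$, and $F$ is weakly continuous. By the averaging lemma \cite{DLM}, the averages $\int F^n\phi(v)\,dv$ with $\phi\in C_c^\infty$ converge strongly in $L^{3/2}_{\rm loc}$. The weighted $L^3$ bound and a density argument then give $\bar a^n\to\bar a$ and $\bar b^n\to\bar b$ strongly in $L^2_{\rm loc}$. So we can pass to the limit in \eqref{weak}.

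Finally, \eqref{en0}, \eqref{tri} and \eqref{unif} give $\limsup_{t\to0}\norm{F(t)}_{L^p_k}\leq\norm{F_0}_{L^p_k}$. By uniform convexity, $F(t)\to F_0$ strongly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(ii)]
We drop the index $n$; all constants are uniform in $n$. It suffices to show that for every small $t>0$, the norm $\norm{F(t)}_{L^\infty_k}$ is bounded and $F(t)$ is bounded below on the product of $\T^3$ with a ball. Theorem \ref{thm:key}(ii) and \eqref{unif} then give uniform bounds \eqref{gauss} on $[2t,T]$, and these pass to the limit.

Only small times are involved, so after a Galilean change of frame we may assume that $F_0^n\geq m$ on $\T^3\times B_\varrho$, with $\varrho\leq1$. By \eqref{Wbound} and \eqref{unif}, $W_{3/2}$ and $M_4$ are bounded in $L^{4p/3}_{t,x}$. Hence, for all subintervals $J$,
\[
w_4(J)\lesssim|J|^\beta,\qquad\beta=\frac14-\frac3{4p}>0 .
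\]

Let $g_-$ be given by \eqref{gminus}, so that $g_-(0)\leq0$. Fix an integer $j$ with $2\beta j/5>N$. For $0\leq i\leq j$ put
\[
H_i=\Big(g_--\frac i{2j}\Big)_+^3,\qquad V_i=\cU(H_i;[0,t]).
\]
The function $(g_-)_+$ is bounded and supported in $\{|v|\leq1\}$. So \eqref{en} gives $V_0\lesssim\int_0^t\int M_4\,dx\lesssim1$. For $i<j$, the function $H_{i+1}$ satisfies \eqref{sub} with $R=C_j\Sigma H_i$ and vanishes at time zero. Thus \eqref{en} and \eqref{tri} give $V_{i+1}\leq C_jt^{2\beta/5}V_i$. It follows that
\[
V_j\leq C_j't^{2\beta j/5}\leq\delta(t/2)^N\qquad\text{for }t\leq t_0,
\]
with $t_0>0$ independent of $n$. Lemma \ref{lem:DG} on $[t/2,t]$ shows that $F(t)\geq3m/4$ on $\T^3\times B_{\varrho/2}$ for $0<t\leq t_0$.

Condition (A) now holds at all these times. We apply Lemma \ref{lem:DG} on $[t/2,t]$ to $G/L$. By \eqref{gplus} and \eqref{unif}, we obtain $\norm{F(t)}_{L^\infty_k}\lesssim t^{-N/p}$.
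\end{proof}

For the perturbative result we use the following consequence of Guo \cite{Guo}, Duan--Liu--Sakamoto--Strain \cite{DLSS} and Cao--Li--Xu \cite[Theorem 1.1]{CLX}. The idea of entering such a smooth perturbative regime through a local smoothing theorem appears in Silvestre--Snelson \cite{SS} for bounded data.

\begin{theorem}[\cite{Guo,DLSS,CLX}]\label{thm:small}
There are $l\geq0$ and $\eps_1>0$ with the following property. Let $\mu+\sqrt\mu f_0\geq0$ have the same total mass, momentum and energy as $\mu$, and let $\norm{\comi v^lf_0}_{H^8(\T^3\times\R^3)}\leq\eps_1$. Then this datum generates a global classical solution $\mu+\sqrt\mu f\geq0$. The function $f$ is bounded in $H^8$, decays exponentially in $L^\infty_xL^2_v$, and is real analytic in $(x,v)$ for $t>0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:global}(i)]
We take $n$ so large that $\norm{F_0^n-\mu}_{L^3_k}\leq2\eps$. In the first three steps we write $F$ for $F^n$. Constants are independent of $n$ and $\eps$, and $o(1)$ denotes a quantity that tends to zero with $\eps$, uniformly in $n$.

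\medskip\noindent{\bf Step 1. A fixed time interval.} By \eqref{Phi},
\[
\iint\Phi_L(G(0))\lesssim\iint\Phi_L(\comi v^k\mu)+\eps^3 .
\]
For small $\eps$, Corollary \ref{cor:close} therefore gives a time $T\leq\min\{1,\tau_*/2\}$, independent of $\eps$, for which \eqref{unif} holds with $p=3$. In particular $M_4$ is bounded in $L^4((0,T)\times\T^3)$.

The relative entropy $\iint(F\log(F/\mu)-F+\mu)$ is nonincreasing in time. Its integrand lies between $(\sqrt F-\sqrt\mu)^2$ and $C(\comi v^2|F-\mu|+|F-\mu|^2)$. Hence
\begin{equation}\label{L1}
\sup_{0\leq t\leq T}\norm{F(t)-\mu}_{L^1}=o(1).
\end{equation}

\medskip\noindent{\bf Step 2. Lower bounds at most times.} Let $\mathcal M$ be the uncentered maximal operator on $\R$. Let $\omega(t)=\norm{W_{3/2}(t)}_{L^4_x}^4$ on $[0,T]$, extended by zero, so that $\int\omega\leq1$. Set
\[
\cG=\{t:\mathcal M\omega(t)\leq K_1\}.
\]
By the maximal inequality, applied twice, both $\R\setminus\cG$ and $\{\mathcal M\one_{\R\setminus\cG}>1/4\}$ have measure at most $C/K_1$. We fix $K_1$ so that each has measure less than $T/16$. For $t\in\cG$ we have
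\begin{equation}\label{goodtime}
w_4([t-\sigma,t])\leq(K_1\sigma)^{1/4}\qquad(0<\sigma\leq t\leq T).
\end{equation}

Define $g_-$ by \eqref{gminus}, with $\varrho=1$ and $m=\inf_{B_1}\mu$. On $\{g_->1/2\}$ we have $|v|\leq1$ and $\mu-F\geq c>0$. By \eqref{L1}, this set has measure $o(1)$ at each time. Since $(g_-)_+$ is bounded and $\Sigma\lesssim M_4$, the estimate \eqref{en} and H\"older's inequality give
\[
\cU\big((g_--\tfrac12)_+^3;[0,T]\big)\lesssim o(1)+\norm{M_4}_{L^4_{t,x}}\Big\Vert\int\one_{g_->1/2}\,dv\Big\Vert_{L^{4/3}_{t,x}}=o(1).
\]
For $t\in\cG\cap[T/2,T]$ we apply Lemma \ref{lem:DG} on $[t-T/4,t]$, with $\beta=1/4$ and with the whole interval as the set of admissible times. For small $\eps$ we obtain
\begin{equation}\label{lower}
F(t)\geq3m/4\quad\text{on }\T^3\times B_{1/2},\qquad t\in\cG\cap[T/2,T].
\end{equation}

\medskip\noindent{\bf Step 3. Upper bound at one time, and smoothness afterwards.} By the choice of $K_1$, there is
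\[
t_*\in\cG\cap[3T/4,7T/8]\qquad\text{with}\qquad\mathcal M\one_{\R\setminus\cG}(t_*)\leq1/4 .
\]
On $I=[t_*-T/4,t_*]$, both conditions in \eqref{morrey} hold. Condition (A) holds on $\cG\cap I$ by \eqref{lower}. Lemma \ref{lem:DG} and \eqref{gplus} give $\norm{F(t_*)}_{L^\infty_k}\leq C$.

We now apply Theorem \ref{thm:key}(ii) on $[t_*,T]$. It gives \eqref{gauss} on $[t_1,T]$, where $t_1=15T/16$, with constants independent of $n$ and $\eps$.

\medskip\noindent{\bf Step 4. Entering the analytic regime.} From now on $F$ is the weak solution obtained as a limit of $F^n$. It satisfies \eqref{L1}, it satisfies \eqref{gauss} on $[t_1,T]$, and it conserves mass, momentum and energy. By interpolation, $F-\mu=o(1)$ uniformly on $[t_1,T]$. On this interval $F\leq Ce^{-\alpha_0|v|^2}$ for some fixed $\alpha_0\in(0,2/5)$.

We improve this exponent by a barrier argument of the kind used in \cite{Sn}. As $|v|\to\infty$ and $\eps\to0$, both $|v|^{-2-\gamma}\bar av\cdot v$ and $|v|^{-2-\gamma}\operatorname{tr}\bar a$ tend to $2$, uniformly in $(t,x)$. Also $\bar c\lesssim\comi v^\gamma$. For $\alpha_0\leq\alpha\leq2/5$ we have $8\alpha^2-4\alpha\leq-4\alpha_0/5$. So for $\eps$ small and $|v|$ large,
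\[
e^{\alpha|v|^2}Q\big(F,e^{-\alpha|v|^2}\big)=4\alpha^2\bar av\cdot v-2\alpha\operatorname{tr}\bar a+\bar c\leq-\tfrac12\alpha_0|v|^{2+\gamma}.
\]
Let $\alpha(t)$ increase linearly from $\alpha_0$ at $t_1$ to $2/5$ at $T$. Because $\gamma>0$, the function $e^{-\alpha(t)|v|^2}$ is a supersolution of $\cT-Q(F,\cdot)$ for $|v|\geq R_0$, with $R_0$ fixed.

For $C_2$ large, $g=\comi v^k(F-C_2e^{-\alpha(t)|v|^2})$ is negative at $t=t_1$ and for $|v|\leq R_0$. It tends to zero at infinity, and it satisfies $\cT g\leq\cL g+\fc g$ for $|v|\geq R_0$, with $\fc$ bounded above. The maximum principle gives $F(T)\leq C_2e^{-2|v|^2/5}$.

Interpolating on unit balls with the uniform bounds on high derivatives, we get
\[
|\partial(F(T)-\mu)|\leq o(1)\,e^{-|v|^2/3}
\]
for every $(x,v)$-derivative $\partial$ of order at most $8$. For small $\eps$, the function $\mu^{-1/2}(F(T)-\mu)$ thus satisfies the hypotheses of Theorem \ref{thm:small}. We continue $F$ for $t\geq T$ by the solution of that theorem. Since $T<\tau_*$, the proof is complete.
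\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}(ii)]
For $\lambda\geq1$, restrict $\lambda F_0(\lambda x,v)$ to $x\in[-\pi,\pi)^3$ and extend it periodically. Its $L^3_k$ norm is at most $\norm{\comi v^kF_0}_{L^3(\R^6)}$. If $\eps_0$ is small, Corollary \ref{cor:close}(ii) with $p=3$ allows $T=1$ in the proof of Theorem \ref{thm:local}(i). By \eqref{unif} and \eqref{Wbound}, the resulting weak solution satisfies
\[
\sup_{0\leq t\leq1}\norm{F(t)}_{L^3_k}+\norm{M_4}_{L^4((0,1)\times\T^3)}\leq C\norm{\comi v^kF_0}_{L^3(\R^6)}.
\]
Undoing the scaling \eqref{scaling}, we obtain a weak solution on $[0,\lambda]$ which is $2\pi\lambda$-periodic in $x$. It satisfies the same bound on a period cell, and its datum equals $F_0$ on $[-\pi\lambda,\pi\lambda)^3\times\R^3$. We let $\lambda\to\infty$. The compactness argument in the proof of Theorem \ref{thm:local}(i) is local in $(t,x)$, so a subsequence converges to a global weak solution. The bound follows by lower semicontinuity.
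\end{proof}

\end{document}
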